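\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumerate,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\EQ}{\mathbb{E}_{\mathbb{Q}}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{Self-repelling walks and two-thirds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the one-dimensional true self-avoiding walk of Amit, Parisi and Peliti and the self-repelling Brownian polymer with compactly supported repulsion, started from their stationary profiles, move on the scale $t^{2/3}$. In particular, their mean square displacement is of order $t^{4/3}$, as conjectured for the polymer by Tarr\`es, T\'oth and Valk\'o.
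\end{abstract}
\maketitle

\section{General introduction}

\subsection{The models and background}

Reinforcement can make a random walk superdiffusive. For the step-reinforced random walk this happens when the parameter $\alpha$ exceeds $1/2$, and the growth exponent is then $\alpha$. Qin \cite{Q} showed that the same threshold separates recurrence from transience in low dimensions. In that model the memory is an urn which ignores the position of the walker, and the exponent can be read off a martingale. Exponents are much harder to find when the memory is attached to the sites.

The classical example is the vertex-reinforced random walk with the decreasing weight $e^{-\beta k}$, introduced by Amit, Parisi and Peliti \cite{APP} in 1983. On $\ZZ$, scaling arguments predict the exponent $2/3$ for every $\beta>0$, see \cite{PP}.

\begin{definition}[True self-avoiding walk]\label{defwalk}
Fix $\beta>0$ and an initial profile $z_0:\ZZ\to\ZZ$. Set $X_0=0$ and
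$$z_t(x):=z_0(x)+\#\{1\le s\le t: X_s=x\},\qquad \eta_t(x):=z_t(x+1)-z_t(x).$$
Given the past, $X_{t+1}$ equals $X_t\pm1$ with probability proportional to $\exp(-\beta z_t(X_t\pm1))$.

Let $\mu$ be the probability measure on $\ZZ$ with $\mu(k)$ proportional to $e^{-\beta k^2/2}$. The \emph{stationary profile} is obtained by taking $(\eta_0(x))_{x\in\ZZ}$ i.i.d.\ with law $\mu$, and then either subtracting $1$ from $\eta_0(0)$ or adding $1$ to $\eta_0(-1)$, each with probability $1/2$.
\end{definition}

Its continuous counterpart is the Brownian polymer of Durrett and Rogers \cite{DR}.

\begin{definition}[Self-repelling Brownian polymer]\label{defpolymer}
Let $U\ge0$ be a smooth, even, nonzero function, supported in $[-1,1]$ and nonincreasing on $[0,\infty)$. Then $V:=U*U$ is also even and nonincreasing on $[0,\infty)$. Given a smooth initial profile $z_0$ and a Brownian motion $B$, set $X_0=0$ and
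$$dX_t=dB_t-\eta_t(X_t)\,dt,\qquad z_t(x):=z_0(x)+\int_0^tV(x-X_s)\,ds,\qquad \eta_t:=\partial_xz_t.$$
The \emph{stationary profile} is given by $\eta_0=U*\xi_0$, where $\xi_0$ is a white noise independent of $B$. Thus $\eta_0$ is a centered Gaussian field with covariance $V$.
\end{definition}

Any compact support can be reduced to $[-1,1]$ by Brownian scaling. We call the two models \emph{the walk} and \emph{the polymer}. In both, $\PP$ denotes the law of the process started from the stationary profile. Time is an integer for the walk.

\subsection{Main results}

Write $X_t^*:=\sup_{s\le t}|X_s|$.

\begin{theorem}\label{main}
The following holds for the walk with any $\beta>0$, and for the polymer.
\begin{enumerate}[(i)]
\item For every $q>0$ there are $c_q,C_q\in(0,\infty)$ such that
$$c_q\,t^{2q/3}\le \EE|X_t|^q\le C_q\,t^{2q/3},\qquad t\ge1.$$
In particular, $\EE X_t^2$ is of order $t^{4/3}$.
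\item There are $c,C\in(0,\infty)$ such that, for $t\ge1$ and $1\le\lambda\le t^{1/3}$,
$$\PP(X^*_t\ge\lambda t^{2/3})+\PP(X^*_t\le \lambda^{-1}t^{2/3})\le Ce^{-c\lambda^3}.$$
\end{enumerate}
\end{theorem}

\begin{corollary}\label{quenched}
In both models, for almost every initial profile, almost surely,
$$c\,t^{2/3}(\log\log t)^{-1/3}\le X_t^*\le C\,t^{2/3}(\log\log t)^{1/3}\quad\text{for all large }t.$$
\end{corollary}

The main step is a sharp gambler's ruin estimate. We state it here for the walk; Proposition \ref{height} covers both models.

\begin{proposition}\label{ruin}
The probability that the walk reaches $L\ge1$ before returning to $0$ lies between $cL^{-1/2}$ and $CL^{-1/2}$.
\end{proposition}

\noindent\textbf{Discussion of the assumptions.} The stationary profile is used in an essential way. It is also the setting of the conjecture in \cite{TTV}. We do not treat the flat profile $z_0\equiv0$, nor polymers whose interaction has unbounded support. We also do not prove convergence to the conjectured scaling limit, the true self-repelling motion. The cubic exponent in the upper tail of Theorem \ref{main}(ii) agrees with the tail of that process \cite{DT}.

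\subsection{Previous results on self-repelling walks}

T\'oth \cite{T} obtained the exponent $2/3$, with limit theorems, when the repulsion acts on edges rather than on vertices. T\'oth and Werner \cite{TW} constructed the true self-repelling motion, and Kosygina and Peterson \cite{KP} proved convergence of the edge-repelled walk to it. T\'oth and Vet\H{o} \cite{TV} treated a continuous-time walk with site repulsion. These results rest on a Ray--Knight structure: at suitable stopping times, the local time profile is a Markov chain in space. No such structure is available for Definitions \ref{defwalk} and \ref{defpolymer}, where information passes both ways across every point.

The closest work is that of Tarr\`es, T\'oth and Valk\'o \cite{TTV}. They found the stationary profile of the polymer and proved by the resolvent method, for a wider class of interactions, that
$$c\,t^{5/4}\le \EE X_t^2\le C\,t^{3/2}$$
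in the sense of Laplace transforms. They conjectured the order $t^{4/3}$. To our knowledge, the exponent had not been determined for either of our two models.

We use two ideas from this literature. One is the Gaussian stationary profile, found in \cite{TTV} for the polymer and in \cite{ETW,HTV} for related lattice models. The other is that time reversal amounts to changing the sign of the profile \cite{TTV,HTV}. Perturbing a stationary state in order to bound a variance is also familiar from growth models, see \cite{BCS}. The new ingredient is the particular perturbation described in Section \ref{secinsert}.

\subsection{Organization of the paper}

Section \ref{secover} states three properties shared by the two models and explains how they give the exponent. They are verified for the walk in Section \ref{secwalk} and for the polymer in Section \ref{secpolymer}. Sections \ref{secheight}--\ref{secend} deduce the main results for both models at once.

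\section{Overview and introduction to the proofs}\label{secover}

\subsection{Notation and some preliminary results}

The positive constants $c,C$ depend only on $\beta$ or $U$ and may change from line to line. Let $T_y$ be the hitting time of $y$. For the polymer we write
$$\xi_t:=\xi_0+\int_0^tU'(\cdot-X_s)\,ds,\qquad\text{so that}\quad\eta_t=U*\xi_t.$$

For an integer $y\ge1$, let $\GG_y$ be generated by the path stopped at $T_y$, together with $(\eta_0(x))_{x<y}$ for the walk, or with the restriction of $\xi_0$ to $(-\infty,y+1]$ for the polymer. Until $T_y$ the process neither reads nor changes the remaining initial data. These are therefore independent of $\GG_y$ and keep their original law. We refer to this as \emph{freshness}. In particular, the centered i.i.d.\ variables
$$g_j:=\eta_0(j)\quad\text{(walk)},\qquad g_j:=\xi_0((j+1,j+2])\quad\text{(polymer)},\qquad j\ge1,$$
are such that $g_j$ is independent of $\GG_j$ and measurable with respect to $\GG_{j+1}$.

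\begin{proposition}\label{stat}
Under $\PP$, the process $\eta_t(X_t+\cdot)$ is stationary and $X$ has stationary increments. Almost surely, $\limsup X_t=+\infty$ and $\liminf X_t=-\infty$.
\end{proposition}

Stationarity alone already shows that the process cannot be too slow.

\begin{lemma}\label{range}
For $t,L\ge1$, one has $\PP(X_t^*\le L)\le C\exp(-ct^2/L^3)$.
\end{lemma}

\begin{proof}
Suppose that $X_t^*\le L$. The nonnegative function $z_t-z_0$ vanishes outside $[-L-2,L+2]$, and its total mass is a constant multiple of $t$. Hence its maximum is at least $ct/L$, and one of $z_0,z_t$ oscillates by at least $ct/L$ on $[-L-3,L+3]$. This interval lies within distance $2L+3$ of both $X_0$ and $X_t$. By stationarity,
$$\PP(X^*_t\le L)\le 2\,\PP\big(z_0\text{ oscillates by at least $ct/L$ on }[-2L-3,2L+3]\big).$$
Now $z_0$ is either a random walk with centered sub-Gaussian increments, one of which is shifted by $1$, or the convolution of $U$ with a Brownian motion. The maximal inequality gives the claim.
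\end{proof}

\subsection{Excursions and time reversal}

In each model we shall define a law $\QQ$ under which $X$ starts with an excursion to the right of $0$ that reaches $1$. From time $T_1$ on, the process follows its usual rule, and freshness holds. Let $\tau$ be the duration of this excursion and $R$ its maximum. For an integer $L\ge1$, set
$$\Lambda(L):=\#\{1\le s\le\tau:X_s=L\}\quad\text{(walk)},\qquad \Lambda(L):=\int_0^\tau U(L+1-X_s)\,ds\quad\text{(polymer)}.$$
In both cases $\Lambda(L)\ge0$, $\Lambda(L)=0$ when $R<L$, and $\sum_L\Lambda(L)\le C\tau$.

Define $\hat g_j$ like $g_j$, with the data at time $\tau$ in place of those at time $0$. Then $\hat g_j-g_j=\Lambda(j+1)-\Lambda(j)$, which vanishes when $R<j$. Therefore
\begin{equation}\label{telescope}
\Lambda(L)=\Lambda(1)+\sum_{j=1}^{L-1}\one_{\{R\ge j\}}(\hat g_j-g_j).
\end{equation}

\begin{proposition}\label{reversal}
Under $\QQ$, the times $\tau$ and $T_y$, $y\ge1$, are a.s.\ finite, and $(R,(\hat g_j)_{j\ge1})$ has the law of $(R,(-g_j)_{j\ge1})$. Moreover, $\EQ\Lambda(1)^4<\infty$ and $m:=\EQ\Lambda(1)>0$.
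\end{proposition}

It follows from \eqref{telescope} that $\EQ\Lambda(L)=m$ for every $L$, and that $\Lambda(L)$ is essentially the difference of two stopped random walks. If these were independent, gambler's ruin would give $\QQ(R\ge L)\asymp L^{-1/2}$. The difficulty is that the final profile might closely follow the initial one. The process would then sweep over long distances while leaving only a thin layer of local time.

\subsection{Inserting an excursion}\label{secinsert}

We rule this out by comparing two scenarios when the process first reaches $y$. In the first, it makes an excursion with law $\QQ$ from a nearby point. In the second it does not, but the initial data near $y$ are biased so that its state has exactly the law it would have after such an excursion. The two futures then have the same law, while the first scenario has deposited an additional mean local time $m$ at every site further to the right. Both scenarios are described by \emph{local} weights, although the excursion may be arbitrarily long.

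Put $a_y:=y+1$ for the walk and $a_y:=y+2$ for the polymer. Let $e_y$ be the excursion above $a_y$ that contains the time $T_{a_y+1}$, translated in space and time so that it starts from $0$.

\begin{proposition}\label{weights}
For each integer $y\ge6$ there are an event $\Gamma_y\in\GG_y$ and nonnegative $\GG_{y+3}$-measurable variables $w_y,u_y$, vanishing outside $\Gamma_y$, with the following properties. Items (i)--(iii) hold under both $\PP$ and $\QQ$.
\begin{enumerate}[(i)]
\item $\PP(\Gamma_y\mid\GG_{y-5})\ge c$.
\item On $\Gamma_y$, $\EE(w_y\mid\GG_y)=\EE(u_y\mid\GG_y)=1$ and $\EE(w_y^2+u_y^2\mid\GG_y)\le C$.
\item On $\Gamma_y$, $\EE(w_y\one_{\{e_y\in A\}}\mid\GG_y)=\QQ((X_s)_{s\le\tau}\in A)$ for every measurable set $A$ of paths.
\item On $\Gamma_y\cap\{T_y<\tau\}$, for every $L\ge y+3$,
$$\EQ\big((w_y-u_y)\Lambda(L)\mid\GG_y\big)=m.$$
\end{enumerate}
\end{proposition}

The variables $w_y-u_y$ are orthogonal when the sites are at least $3$ apart, and each has a fixed correlation with $\Lambda(L)$. This bounds the second moment of $\Lambda(L)$ from below and gives the gambler's ruin estimate. Item (iii) then produces a slow excursion in each new block of sites with probability bounded below, whatever happened before. This yields the upper tail in Theorem \ref{main}.

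\section{Proofs of the main results}

\subsection{Proof for the walk}\label{secwalk}

Put $\phi(u):=1/(1+e^{\beta u})$. From $x$, the walk steps to the right with probability $\phi(\eta(x-1)+\eta(x))$.

Fix a nearest-neighbor path $x_0,\dots,x_n$ and a profile $z_0$, and let $z_{k+1}=z_k+\delta_{x_{k+1}}$. Let $\rho(z)$ be the product of $\mu(z(x+1)-z(x))$ over a finite interval containing the path and its neighbors. For adjacent $x,x'$, set
$$J(x,x',z):=\rho(z)e^{\beta(z(x)-z(x'))},\qquad M(x,z):=J(x,x-1,z)+J(x,x+1,z).$$
The transition probabilities are $J/M$. Since $\mu(k\pm1)=\mu(k)e^{\mp\beta k-\beta/2}$, the weight $M(0,\cdot)$ is proportional to the law of the stationary profile.

Define $z_k^*:=\delta_{x_k}-z_k$. Then $z_k^*=z^*_{k+1}+\delta_{x_k}$, so these are the successive profiles along the reversed path. We claim that
\begin{equation}\label{balance}
J(x_{k+1},x_k,z^*_{k+1})=J(x_k,x_{k+1},z_k),\qquad M(x,\delta_x-z)=M(x,z).
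\end{equation}
The first identity holds because $z^*_{k+1}=-z_k$ and $\mu$ is symmetric. For the second, let $b=z(x)-z(x-1)$ and $b'=z(x+1)-z(x)$. Then
$$M(x,\delta_x-z)=\rho(z)\,e^{\beta(b-b'-1)}\big(e^{\beta(1+b')}+e^{\beta(1-b)}\big)=\rho(z)\big(e^{\beta b}+e^{-\beta b'}\big)=M(x,z).$$
Up to a constant, the joint probability of the initial gradients in our interval and of the path is
\begin{equation}\label{pathweight}
\prod_{k=0}^{n-1}J(x_k,x_{k+1},z_k)\Big/\prod_{k=1}^{n-1}M(x_k,z_k).
\end{equation}
By \eqref{balance}, this is unchanged when the path is reversed and started from $z_n^*$.

We define $\QQ:=\PP(\cdot\mid X_1=1)$. Under $\QQ$, the variables $\eta_0(0)+1$ and $\eta_0(x)$, $x\ne0$, are i.i.d.\ with law $\mu$.

\begin{proof}[Proof of Proposition \ref{stat} for the walk]
By \eqref{balance}, the total weight entering the state $(x,z)$ is
$$\sum_{x'=x\pm1}J(x',x,z-\delta_x)=M(x,\delta_x-z)=M(x,z).$$
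Hence the Markov chain $\omega_t:=\eta_t(X_t+\cdot)$ is stationary, and so are the increments of $X$.

Suppose that $\QQ(\tau=\infty)>0$. By Poincar\'e's recurrence theorem, a.s.\ on $\{X_s>0\text{ for all }s\ge1\}$ there are infinitely many $t$ with $X_s>X_t$ for all $s>t$. So $X_t\to+\infty$ on this event.

Let $h^\pm(\omega)$ be the probability that $X_t\to\pm\infty$ when the initial gradients are $\omega$. The martingale $h^+(\omega_t)$ is stationary and converges to an indicator, so $h^+\in\{0,1\}$ a.e. On the other hand, by the ergodic theorem there is a.s.\ some $y\ge1$ such that an excursion from $y$, with gradients $\eta_0(y)-1,\eta_0(y+1),\dots$, escapes to $+\infty$ with positive probability. A straight run from $0$ to $y$ has positive probability and produces exactly these gradients. Thus $h^+>0$, and so $h^+=1$, a.e. By reflection $h^-=1$ a.e.\ as well, which is impossible.

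Hence $\tau<\infty$ a.s. By reflection and stationarity, the walk returns to every site that it visits, and so visits it infinitely often. If $x$ were visited infinitely often and a neighbor only finitely often, the probability of stepping from $x$ to that neighbor would stay bounded below, a contradiction. So every site is visited.
\end{proof}

\begin{proof}[Proof of Proposition \ref{reversal} for the walk]
The finiteness statements follow from Proposition \ref{stat}. Apply the invariance of \eqref{pathweight} to excursions. It shows that reversing the excursion, and taking $-\eta_\tau(0)-1,-\eta_\tau(1),-\eta_\tau(2),\dots$ as initial gradients at $0,1,2,\dots$, preserves their joint law under $\QQ$. This operation does not change $R$. In particular,
\begin{equation}\label{exitlaw}
(\eta_\tau(x))_{x\ge0}\ \text{are i.i.d.\ with law $\mu$ under }\QQ.
\end{equation}
Finally, $\Lambda(1)=1+\eta_\tau(0)-\eta_0(0)$ has all moments, and $m=2$.
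\end{proof}

\begin{proof}[Proof of Proposition \ref{weights} for the walk]
Take $\Gamma_y:=\{\eta_0(y-1)\le0\}$. Item (i) follows from freshness.

Write $T=T_y$ and $b=\eta_T(y-1)$. At time $T$, the site $y$ has been visited once and $y-1$ at least once. So $\eta_T(y)=\eta_0(y)-1$, and $b\le0$ on $\Gamma_y$. On $\Gamma_y$, set
$$
w_y:=\frac{\one_{\{\eta_0(y)=0,\ X_{T+2}=y+2\}}}{\mu(0)\,\phi(b-1)\,\phi(\eta_0(y+1)-1)},\qquad
u_y:=\frac{\one_{\{\eta_0(y)=1,\ X_{T+1}=y+1\}}\;e^{\beta\eta_0(y+1)-\beta/2}}{\mu(1)\,\phi(b)}.
$$
The factors $\phi$ are the probabilities of the prescribed steps, and $e^{\beta k-\beta/2}\mu(k)=\mu(k-1)$. So both conditional means equal $1$. The second moments are bounded because $\phi(b-1)\ge\phi(b)\ge1/2$ and $\mu$ has all exponential moments. This proves (ii).

Under either weight, the walk is at $y+1$ at time $T+1$, and the gradients $\eta(x)$, $x<y$, are those at time $T$.
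\begin{itemize}
\item Under $w_y$, we have $\eta_{T+1}(y)=0$, the variables $\eta_{T+1}(y+1)+1,\eta_{T+1}(y+2),\dots$ are i.i.d.\ with law $\mu$, and the next step is to the right. This proves (iii). By \eqref{exitlaw}, when the walk returns to $y+1$ we have $\eta(y)=1$, and $\eta(y+1),\eta(y+2),\dots$ are i.i.d.\ with law $\mu$.
\item Under $u_y$, already at time $T+1$ we have $\eta(y)=1$, and $\eta(y+1),\eta(y+2),\dots$ are i.i.d.\ with law $\mu$.
\end{itemize}
Thus the state at the end of $e_y$ under $w_y$ has the same conditional law as the state at time $T+1$ under $u_y$. On $\{T<\tau\}$, both times precede $\tau$. By the Markov property, the later contributions to $\Lambda(L)$ have the same mean, which is finite by (ii) and \eqref{telescope}. Nothing is contributed to $\Lambda(L)$ up to time $T+1$, and $e_y$ contributes $\EQ\Lambda(L-a_y)=m$ on average. This proves (iv).
\end{proof}

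\subsection{Proof for the polymer}\label{secpolymer}

\begin{proof}[Proof of Proposition \ref{stat} for the polymer]
It is proved in \cite{TTV} that, for smooth, rapidly decaying, positive definite $V$, the centered Gaussian law with covariance $V$ is invariant and ergodic for the Markov process $\eta_t(X_t+\cdot)$. This gives the first assertion. By ergodicity, the event $\{\sup_tX_t=\infty\}$ has probability $0$ or $1$. By reflection, $\{\inf_tX_t=-\infty\}$ has the same probability. Lemma \ref{range}, which used only stationarity, shows that at least one of them occurs a.s.
\end{proof}

Given an initial noise $\xi$ and a continuous path $\gamma$ on $[0,t]$, define $\xi_s,\eta_s,z_s$ by the formulas above with $\gamma$ in place of $X$. By Girsanov's theorem and It\^o's formula, the density of the polymer with respect to Wiener measure is $D(\xi,\gamma)$, where
\begin{equation}\label{girsanov}
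\log D(\xi,\gamma)=z_0(\gamma_0)-z_t(\gamma_t)+tV(0)+\frac12\int_0^t\big(\partial_x\eta_s-\eta_s^2\big)(\gamma_s)\,ds.
\end{equation}
This density is multiplicative under concatenation of paths. Suppose that $t\le1$ and that $\gamma$ stays in an interval of length at most $4$ on which $\eta_0$ has $C^1$ norm at most $N$. Then
\begin{equation}\label{Dbound}
-C(1+N)-CtN^2\le\log D(\xi,\gamma)\le C(1+N).
\end{equation}

Let $\mathbf n$ be It\^o's measure of positive Brownian excursions. We use its invariance under time reversal and the compensation formula, see \cite[Chapter XII]{RY}. Define a measure $Q_\xi$ on paths as follows. Restrict $\mathbf n$ to excursions that reach $1$, stop them at $T_1$, weight them by $D(\xi,\cdot)$, and continue with the polymer dynamics.

The total mass $q(\xi)$ of $Q_\xi$ is positive and depends only on the noise in $[-1,2]$. It is at most the $D$-weighted mass of the excursions still alive at time $T_1\wedge1$. Hence \eqref{Dbound} gives
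\begin{equation}\label{qbound}
q(\xi)\le C\exp\big(C\|U*\xi\|_{C^1[0,1]}\big).
\end{equation}
When $\xi$ is a white noise, this norm has Gaussian tails, so $q(\xi)$ has all moments. Let $\bar q$ be its mean. We define $\QQ$ as the joint law of $\xi_0$ and the path obtained by integrating $Q_{\xi_0}/\bar q$ against the white noise law.

\begin{proof}[Proof of Proposition \ref{reversal} for the polymer]
By the Cameron--Martin theorem, the law of $\xi_{T_1}$ under $\QQ$ is absolutely continuous with respect to white noise. So $\tau$ and all $T_y$ are finite, by Proposition \ref{stat}. Consequently, the pair formed by $\xi_0$ and the whole excursion has density $\one_{\{R\ge1\}}D/\bar q$ with respect to the product of white noise and $\mathbf n$.

Fix an excursion $\gamma$ of duration $t$ and let $\gamma^*$ be its reversal. If $\gamma^*$ is started from $\xi^*:=-\xi_t$, its noise at time $s$ is $-\xi_{t-s}$. By \eqref{girsanov},
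$$D(\xi^*,\gamma^*)=D(\xi,\gamma)\exp\Big(-\int_0^t\partial_x\eta_s(\gamma_s)\,ds\Big).$$
Put $h:=\xi_t-\xi\in L^2$. Since $U'$ is odd,
$$\langle\xi,h\rangle+\tfrac12\|h\|_2^2=\int_0^t\langle\xi_s,U'(\cdot-\gamma_s)\rangle\,ds=-\int_0^t\partial_x\eta_s(\gamma_s)\,ds.$$
Thus $D(\xi,\gamma)=D(\xi^*,\gamma^*)\exp(-\langle\xi,h\rangle-\frac12\|h\|_2^2)$. By the Cameron--Martin formula and the symmetries of white noise and of $\mathbf n$, the map $(\xi,\gamma)\mapsto(\xi^*,\gamma^*)$ preserves the law of the pair. This gives the identity in law, and shows that
\begin{equation}\label{exitlaw2}
\xi_\tau\ \text{has density $q(-\xi)/\bar q$ with respect to white noise.}
\end{equation}
Hence $\Lambda(1)=(\xi_\tau-\xi_0)((-1,2])$ has all moments. Its mean is positive because $\QQ(R>2)>0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{weights} for the polymer]
Write $a=a_y=y+2$. Split $\xi_0=\xi^-+\xi^+$ into its restrictions to $(-\infty,y+1]$ and $(y+1,\infty)$. Let $A_t$ be the time spent above $y-3$ up to time $t$, and set
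$$\Gamma_y:=\big\{A_{T_y}\le1,\ \ \|U*\xi^-\|_{C^1[y-3,y+3]}\le K_0\big\}.$$

\emph{Step 1: proof of (i).} The second condition in $\Gamma_y$ involves only the noise in $(y-4,y+1]$. By freshness, it has conditional probability at least $1/2$ given $\GG_{y-5}$, if $K_0$ is large. Condition also on the noise, and suppose that this bound holds.

Since $V$ is nonincreasing on $[0,\infty)$, time spent below $y-3$ contributes a nonnegative drift at every point above $y-3$. So, while $X_t\in(y-3,y)$ and $A_t\le1$, the drift is at least $-K_1$, where $K_1:=K_0+\|V'\|_\infty$. By Tanaka's formula, as long as $t\le T_y$ and $A_t\le1$,
$$(X_t-y+3)^+\ge \widetilde B(A_t)-K_1,$$
where $\widetilde B$ is a Brownian motion independent of what we have conditioned on. If $\widetilde B(1)>3+K_1$, then $A_{T_y}\le1$. This proves (i).

\emph{Step 2: the weights.} Work on $\Gamma_y$, conditionally on $\GG_y$, and measure time from $T_y$. Let $\sigma$ be the minimum of a small constant $\varepsilon\le1$ and the exit time from $(y-1,y+3)$. Let $\ell_t$ be the local time at $a$, normalized to match $\mathbf n$. Let $D_t$ be the density \eqref{girsanov} of the path run for time $t$ after $T_y$. On $(a-1,\infty)$ the current noise is $\xi^++h_t$, where $h_t\in L^2$ depends only on that piece of path. Put
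$$\chi_t:=D_t^{-1}\exp\big(-\langle\xi^+,h_t\rangle-\tfrac12\|h_t\|_2^2\big).$$
The first factor turns the path into a Brownian motion independent of $\xi^+$. The second makes $\xi^++h_t$ a white noise on $(a-1,\infty)$, whatever the path. Therefore, for nonnegative $F$,
\begin{equation}\label{steer}
\EE\Big(\int_0^\sigma\chi_tF(\xi_t)\,d\ell_t\,\Big|\,\GG_y\Big)=\kappa\,\widetilde\EE F(\widetilde\xi).
\end{equation}
Here $\kappa>0$ is the mean of $\ell_\sigma$ for Brownian motion. The restriction of $\widetilde\xi$ to $(a-1,\infty)$ is a white noise, independent of its restriction to $(-\infty,a-1]$.

Let $\vartheta$ be the starting time of $e_y$. It is the only excursion above $a$ that reaches $a+1$ and can start before $\sigma$. Below, $Q_\xi$ and $q$ are translated to the point $a$. The compensation formula and the multiplicativity of $D$ give
\begin{equation}\label{compensate}
\EE\big(\one_{\{\vartheta<\sigma\}}\chi_\vartheta F(\xi_\vartheta,e_y)\,\big|\,\GG_y\big)
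=\EE\Big(\int_0^\sigma\chi_t\int F(\xi_t,e)\,Q_{\xi_t}(de)\,d\ell_t\,\Big|\,\GG_y\Big).
\end{equation}
On $\Gamma_y$, set
$$w_y:=\frac{\one_{\{\vartheta<\sigma\}}\,\chi_\vartheta}{\kappa\bar q},\qquad u_y:=\frac1{\kappa\bar q}\int_0^\sigma\chi_t\,q(-\xi_t)\,d\ell_t.$$
They depend only on the path up to $T_{y+3}$ and on the initial noise in $(-\infty,y+4]$, so they are $\GG_{y+3}$-measurable. By \eqref{steer} and \eqref{compensate}, both have conditional mean $1$, and (iii) holds.

\emph{Step 3: second moments.} Let $N:=\|U*\xi^+\|_{C^1[y-1,y+3]}$. It is independent of $\GG_y$ and has Gaussian tails. On $\Gamma_y$, for $t\le\sigma$, the $C^1$ norm of $\eta_t$ on $[y-1,y+3]$ is at most $C+N$, and $|\langle\xi^+,h_t\rangle|\le N$. By \eqref{Dbound} and \eqref{qbound},
$$\sup_{t\le\sigma}\chi_t\big(1+q(-\xi_t)\big)\le \exp\big(C(1+N)+C\varepsilon N^2\big).$$
For small $\varepsilon$ the right-hand side has a bounded fourth moment. So does $\ell_\sigma$, by Tanaka's formula. This proves (ii).

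\emph{Step 4: proof of (iv).} Let $H(\xi)$ be the expected contribution to $\Lambda(L)$ of the polymer started at $a$ with noise $\xi$ and stopped at $0$. On $\{T_y<\tau\}$, the polymer neither hits $0$ nor contributes to $\Lambda(L)$ during $[0,\sigma]$. The Markov property and \eqref{steer} give
$$\EQ(u_y\Lambda(L)\mid\GG_y)=\bar q^{-1}\,\widetilde\EE\big(q(-\widetilde\xi)H(\widetilde\xi)\big).$$
This is finite by (ii) and \eqref{telescope}.

Under $w_y$, the excursion $e_y$ contributes $\EQ\Lambda(L-a)=m$ on average. It neither reads nor changes the noise in $(-\infty,a-1]$. By \eqref{steer}, \eqref{compensate} and \eqref{exitlaw2}, the noise at its end has density $q(-\cdot)/\bar q$ with respect to the law of $\widetilde\xi$. Hence
$$\EQ(w_y\Lambda(L)\mid\GG_y)=m+\bar q^{-1}\,\widetilde\EE\big(q(-\widetilde\xi)H(\widetilde\xi)\big),$$
and (iv) follows.
\end{proof}

\subsection{The height of an excursion}\label{secheight}

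From now on we treat the two models together. Put
$$p(j):=\QQ(R\ge j),\qquad \Sigma_L:=\sum_{j=1}^Lp(j),$$
so that $1\le\Sigma_L\le L$.

\begin{proposition}\label{height}
For all integers $L\ge1$,
$$\EQ\Lambda(L)=m,\qquad \EQ\Lambda(L)^2\le C\sqrt L,\qquad cL^{-1/2}\le p(L)\le CL^{-1/2}.$$
\end{proposition}

\begin{proof}
\emph{Upper bounds on the moments.} Since $\{R\ge j\}\in\GG_j$, freshness shows that
$$S_L:=\sum_{j<L}\one_{\{R\ge j\}}g_j$$
is a martingale in $L$. Its predictable quadratic variation is at most $C\sum_{j\le L}\one_{\{R\ge j\}}$. This last sum is at most $L$ and has mean $\Sigma_L$. So $\EQ S_L^2\le C\Sigma_L$, and Rosenthal's inequality \cite[Theorem 2.12]{HH} gives $\EQ S_L^4\le CL\Sigma_L$.

By Proposition \ref{reversal}, the corresponding sum of the $\hat g_j$ has the law of $-S_L$. Hence \eqref{telescope} yields
\begin{equation}\label{moments}
\EQ\Lambda(L)=m,\qquad\EQ\Lambda(L)^2\le C\Sigma_L,\qquad \EQ\Lambda(L)^4\le CL\Sigma_L.
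\end{equation}

\emph{Lower bound on the second moment.} Let
$$Y:=\sum_{y=6}^{L-3}\one_{\{T_y<\tau\}}(w_y-u_y),\qquad \nu:=\sum_{y=6}^{L-3}\QQ(\Gamma_y,\,T_y<\tau).$$
The term of index $y$ in $Y$ is $\GG_{y+3}$-measurable and has conditional mean zero given $\GG_y$. Splitting the sum according to $y$ modulo $3$ and using Proposition \ref{weights}(ii), we get $\EQ Y^2\le C\nu$. By Proposition \ref{weights}(iv), $\EQ(Y\Lambda(L))=m\nu$. The Cauchy--Schwarz inequality now gives $\EQ\Lambda(L)^2\ge c\nu$.

By Proposition \ref{weights}(i),
$$\QQ(\Gamma_y,\,T_y<\tau)\ge\QQ(\Gamma_y,\,T_{y-5}<\tau)-\QQ(T_{y-5}<\tau<T_y)\ge c\,p(y-5)-\big(p(y-5)-p(y)\big).$$
The differences telescope, so $\nu\ge c\Sigma_L-C$. As also $\EQ\Lambda(L)^2\ge m^2$, we conclude that
\begin{equation}\label{lowervar}
\Sigma_L\le C\,\EQ\Lambda(L)^2.
\end{equation}

\emph{Conclusion.} By \eqref{lowervar}, H\"older's inequality and \eqref{moments},
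$$\Sigma_L\le C\big(\EQ\Lambda(L)\big)^{2/3}\big(\EQ\Lambda(L)^4\big)^{1/3}\le C(L\Sigma_L)^{1/3}.$$
Thus $\Sigma_L\le C\sqrt L$. It follows that $\EQ\Lambda(L)^2\le C\sqrt L$ and $p(L)\le\Sigma_L/L\le CL^{-1/2}$. Finally, $\Lambda(L)$ vanishes unless $R\ge L$, so $m^2\le p(L)\,\EQ\Lambda(L)^2$. This is the lower bound on $p(L)$.
\end{proof}

\subsection{Crossing times}

We first show that a positive fraction of the excursions of height about $r$ last at least a constant times $r^{3/2}$.

\begin{lemma}\label{slow}
There are an integer $K$ and $\delta>0$ such that, for every integer $r\ge1$, the set $\mathcal A_r$ of excursions with $r\le R<Kr$ and $\tau\ge\delta r^{3/2}$ satisfies $cr^{-1/2}\le\QQ(\mathcal A_r)\le Cr^{-1/2}$.
\end{lemma}

\begin{proof}
The upper bound follows from $\QQ(\mathcal A_r)\le p(r)$. Let $Y:=\sum_{L=r}^{2r-1}\Lambda(L)$. Then $Y\le C\tau$, and $Y=0$ when $R<r$. By Proposition \ref{height}, $\EQ Y=mr$ and $\EQ Y^2\le Cr^{5/2}$. Hence
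$$\EQ(Y;\,R\ge Kr)\le Cr^{5/4}p(Kr)^{1/2}\le CK^{-1/4}r,\qquad \EQ(Y;\,\tau<\delta r^{3/2})\le C\delta r^{3/2}p(r)\le C\delta r.$$
For large $K$ and small $\delta$, we obtain $\EQ(Y;\mathcal A_r)\ge mr/2$. The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\begin{lemma}\label{block}
There is $c_0>0$ such that, for all integers $b\ge1$ and $r\ge10$,
$$\PP\big(T_{b+(K+2)r}-T_b\ge\delta r^{3/2}\,\big|\,\GG_b\big)\ge c_0.$$
\end{lemma}

\begin{proof}
Let $I$ be the set of multiples of $3$ in $[b+5,b+r]$, and put
$$W:=\sum_{y\in I}W_y,\qquad W_y:=w_y\one_{\{e_y\in\mathcal A_r\}}.$$
If $W>0$, then an excursion of duration at least $\delta r^{3/2}$ takes place after $T_b$ and stays below $b+(K+2)r$. It therefore suffices to bound $\PP(W>0\mid\GG_b)$ from below.

By Proposition \ref{weights}(i), (iii) and Lemma \ref{slow}, $\EE(W\mid\GG_b)\ge c\sqrt r$. By Proposition \ref{weights}(ii), $\sum_{y\in I}\EE(W_y^2\mid\GG_b)\le Cr$.

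Now let $y<y'$ belong to $I$. If $W_y>0$, then $T_{y'}$ occurs during $e_y$, because $a_y+1\le y'\le a_y+r$. Denote this event by $E_{y,y'}$. Both $E_{y,y'}$ and $w_y$ are $\GG_{y'}$-measurable. Applying Proposition \ref{weights}(iii) first at $y'$ and then at $y$, we get
$$\EE(W_yW_{y'}\mid\GG_b)\le\QQ(\mathcal A_r)\,\EE(w_y\one_{E_{y,y'}}\mid\GG_b)\le\QQ(\mathcal A_r)\,p(y'-a_y)\le Cr^{-1/2}(y'-y)^{-1/2}.$$
The sum over all such pairs is at most $Cr$. Thus $\EE(W^2\mid\GG_b)\le Cr$, and
$$\PP(W>0\mid\GG_b)\ge\frac{\EE(W\mid\GG_b)^2}{\EE(W^2\mid\GG_b)}\ge c_0.\qedhere$$
\end{proof}

\begin{proposition}\label{tail}
For $t,L\ge1$, one has $\PP(X_t^*\ge L)\le C\exp(-c\min\{L,L^3/t^2\})$.
\end{proposition}

\begin{proof}
We may assume that $L$ is an integer. By reflection, it suffices to bound $\PP(T_L\le t)$. Let $A$ be a large constant, and put
$$r:=\max\{10,\lceil At^2/L^2\rceil\},\qquad n:=\Big\lfloor\frac{L-1}{(K+2)r}\Big\rfloor.$$
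Then $n\ge c(A)\min\{L,L^3/t^2\}-1$. We may suppose that $n\ge1$, in which case $n\ge L/(4(K+2)r)$.

The interval $[1,L]$ contains $n$ consecutive blocks of length $(K+2)r$. Call a block slow if the hitting times of its endpoints differ by at least $\delta r^{3/2}$. By Lemma \ref{block}, the number of slow blocks stochastically dominates a binomial variable with parameters $n$ and $c_0$. So it is at least $c_0n/2$, except with probability $e^{-c_0n/8}$. On that event,
$$T_L\ge\frac{c_0\delta}{8(K+2)}L\sqrt r\ge\frac{c_0\delta\sqrt A}{8(K+2)}\,t>t,$$
provided that $A$ was chosen large enough.
\end{proof}

\subsection{Proof of the main results}\label{secend}

\begin{proof}[Proof of Theorem \ref{main}]
Part (ii) follows from Proposition \ref{tail} and Lemma \ref{range}. Proposition \ref{tail} also gives $\PP(X_t^*\ge\lambda t^{2/3})\le Ce^{-c\lambda}$ for all $\lambda,t\ge1$. Hence $\EE(X_t^*)^q\le C_qt^{2q/3}$, which implies the upper bound in (i).

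For the lower bound, let $k$ be a large integer. We have
$$X^*_{kt}\le\sum_{i=0}^{k-1}|X_{(i+1)t}-X_{it}|+\max_{0\le i<k}\ \sup_{s\le t}|X_{it+s}-X_{it}|.$$
By Lemma \ref{range}, the left-hand side has mean at least $c(kt)^{2/3}$. By stationarity of the increments, the last term has mean at most $(k\,\EE(X_t^*)^2)^{1/2}\le Ck^{1/2}t^{2/3}$. Therefore
$$k\,\EE|X_t|\ge\big(ck^{2/3}-Ck^{1/2}\big)t^{2/3}.$$
Fixing $k$ large, we obtain $\EE|X_t|\ge ct^{2/3}$. Since $\EE X_t^2\le Ct^{4/3}$, the Paley--Zygmund inequality gives $\PP(|X_t|\ge ct^{2/3})\ge c$. This implies the lower bound in (i) for every $q>0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{quenched} and Proposition \ref{ruin}]
Apply Theorem \ref{main}(ii) with $t=2^k$ and $\lambda=A(\log k)^{1/3}$, where $A$ is large. The Borel--Cantelli lemma and the monotonicity of $X_t^*$ give the bounds $\PP$-a.s. By Fubini's theorem, they hold a.s.\ for almost every initial profile.

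For the walk, the probability of reaching $L$ before returning to $0$ is $p(L)/2$. So Proposition \ref{ruin} follows from Proposition \ref{height}.
\end{proof}

\end{document}
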